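\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\bc}{\mathbf c}
\newcommand{\ff}{\mathbf f}
\newcommand{\lap}{\lessapprox}

\title{An inverse theorem for the large sieve with a quasi-polylogarithmic range of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N35, 11B30, 11L40}
\keywords{Inverse sieve conjecture, quadratic residues, trace method}

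\begin{document}
\begin{abstract}
Suppose that $A\subseteq[N]$ misses a proportion $\delta$ of the residue classes modulo each prime $p\le\exp(C(\log\log N)^5)$. We show that all but $o(\sqrt N)$ elements of $A$ are values of at most $\log_2(1/\delta)$ rational quadratics. With more primes, the number of exceptions falls to $\sqrt N\exp(-c\log N/(\log\log N)^4)$. In particular, if $|A|\gg\sqrt N$ and $|A_p|\le p/2+O(1)$ in the short range, then one integral quadratic takes $\gg\sqrt N$ values in $A$.
\end{abstract}
\maketitle

\section{Introduction}
Write $[N]=\{1,\ldots,N\}$, and let $A_p$ be the image of a set $A\subseteq[N]$ modulo a prime $p$. If every $A_p$ omits a fixed proportion of the residue classes, the large sieve \cite{Mon} gives $|A|\le N^{1/2+o(1)}$. The values of a quadratic attain this exponent, and the inverse problem is to show that nothing else does; see \cite{CL,HV,GH}. One formulation is the following \cite[Conjecture~1.1]{CMPY}.

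\begin{conjecture}\label{conj}
Fix $\alpha>0$ and let $N$ be large. If $A\subseteq[N]$, $|A|\ge\alpha\sqrt N$, and $|A_p|\le(p+1)/2$ for all $p\le\sqrt N$, then $|A\cap q(\Z)|\gg_\alpha|A|$ for some quadratic $q\in\Q[x]$.
\end{conjecture}

Hanson \cite{Han} found $\gg\log N$ elements of such a set on one quadratic. Croot, Mao, Pohoata and Yip \cite[Theorems~1.2 and~1.5]{CMPY} found a quadratic $m\pm x^2$ containing
\[
 \exp\left(c\frac{\sqrt{\log N}}{\log\log N}\right)
 \qquad\text{or}\qquad
 \exp\left(c\sqrt{\frac{\log N}{\log\log N}}\right)
\]
elements, using only the primes up to $\frac14\log N$ or $(\log N)^{1+\epsilon}$, respectively. They also proved that at the cutoff $\frac14\log N$ the first bound is best possible, even among all quadratics in $\Z[x]$ \cite[Theorem~1.3]{CMPY}.

How far must the cutoff be raised before the whole of $A$ becomes quadratic? Green and Harper \cite[Section~1]{GH} suggested that a small range of primes might already force algebraic structure. We show that a quasi-polylogarithmic range does so, and that any fixed proportion of missing classes is enough.

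\begin{theorem}\label{thm:main}
Fix $0<\delta<1$. There are positive constants $C,c,N_0$, depending only on $\delta$, with the following property. Let $N\ge N_0$ and $X\ge\exp(C(\log\log N)^5)$, and let $A\subseteq[N]$ satisfy
\[
 |A_p|\le(1-\delta)p\qquad\text{for every prime }\sqrt{\log N}<p\le X.
\]
Then there are quadratics $\psi_1,\ldots,\psi_t\in\Q[x]$, with $0\le t\le\log_2(1/\delta)$, such that
\[
 \Bigl|A\setminus\bigcup_{i\le t}\psi_i(\Z)\Bigr|
 \le\sqrt N\left(X^{-c}+\exp\left(-c\frac{\log N}{(\log\log N)^4}\right)\right).
\]
\end{theorem}

A union of $t$ translates of the squares occupies $(1-2^{-t}+o(1))p$ classes, which accounts for the bound on $t$. The term $X^{-c}$ is tied to the least quadratic nonresidue. Indeed, if a nonsquare $\kappa$ is a square modulo every prime up to $X$, then the numbers $\kappa y^2$ can be added to the squares without affecting the hypothesis. For large $X$ the theorem describes all sets of size at least $\sqrt N\exp(-(\log N)^{1-\epsilon})$, whereas the bounds of \cite{CMPY} become trivial below $\sqrt N\exp(-\sqrt{\log N})$.

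For sets of size $\gg\sqrt N$ we obtain Conjecture~\ref{conj} with the cutoff $\sqrt N$ replaced by the short one.

\begin{corollary}\label{cor:main}
There is an absolute constant $C$ with the following property. Fix $\alpha>0$ and $C'\ge0$, and let $N$ be large. Suppose that $A\subseteq[N]$, $|A|\ge\alpha\sqrt N$, and $|A_p|\le p/2+C'$ for all $p\le\exp(C(\log\log N)^5)$. Then
\begin{enumerate}[(i)]
\item $|A\cap\psi(\Z)|=(1-o(1))|A|$ for some quadratic $\psi\in\Q[x]$;
\item $|A\cap q(\Z)|\gg_\alpha\sqrt N$ for some quadratic $q\in\Z[x]$;
\item $|A\cap q(\Z)|\ge\exp(c_\alpha\log N/\log\log N)$ for some $q(x)=m+x^2$ with $m\in\Z$.
\end{enumerate}
\end{corollary}

The scale in (iii) is optimal for the quadratics $m\pm x^2$. To see this, take $A=\{2y^2\}\cap[N]$. Two common values force $|m|\le2N^2$, and then $2y^2\mp x^2=m$ has $O(\tau(|m|)\log N)$ relevant solutions.

We do not reach a polylogarithmic cutoff, nor a power saving of the kind predicted in \cite[Conjecture~1.5]{GH}.

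Several ideas come from OpenAI's preprint on the inverse Goldbach problem \cite{OAI}, which does not assert an inverse sieve theorem. These are the weighting of a positive moment by small primes, the elimination of a modulus by Cauchy--Schwarz (compare also \cite{DFI}), and the passage from quadratic characters to a rational centre. Our Section~\ref{sec:quad} adapts \cite[Section~3]{OAI}, but no result of that preprint is assumed. The main new ingredient is Proposition~\ref{prop:trace}.

\medskip
\noindent\textbf{Notation.}
The letter $p$ is reserved for primes, $\chi_p$ is the Legendre symbol, $\Z_p$ is the ring of $p$-adic integers, and $e(x)=\exp(2\pi ix)$. The number of prime factors of $n$ is $\omega(n)$, and a bar over an integer denotes a modular inverse. Norms on finite sets use the uniform probability measure unless we say otherwise. On $\Z/q\Z$ we put $\widehat f(t)=\E_nf(n)e(-tn/q)$. Throughout, $A$ is a nonempty set as in Theorem~\ref{thm:main}, $N$ is large, and
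\[
 L=\log\log N,\quad Y=\exp(C_1L^5),\quad k_0=\frac{\log N}{\log Y},\quad
 K=(\log N)^{k_0}=\exp\left(\frac{\log N}{C_1L^4}\right).
\]
The constant $C_1=C_1(\delta)$ is chosen after all the others, and $C=2C_1$. Let $\cP$ be the set of primes in $(Y,2Y]$. We write $U\lap V$ if $|U|\le K^{O(1)}V$ with an \emph{absolute} exponent. Thus $Y$, $(\log N)^{O(k_0)}$ and $\exp(O(\sqrt{\log N}))$ are all $\lap1$. So is the number of divisors of a positive integer $n\le N^{O(1)}$ that are composed of primes in $\cP$.

\medskip
\noindent\textbf{Organization.}
After an outline in Section~\ref{sec:outline}, we convert the sieve problem into a Fourier sum in Section~\ref{sec:moment}. Sections~\ref{sec:flat}, \ref{sec:trace} and~\ref{sec:quad} estimate this sum for three kinds of local functions. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:end}.

\section{Outline of the proof}\label{sec:outline}
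Suppose that mean-zero functions $f_p$, $p\in\cP$, have a positive average on $A$. We form a nonnegative product of such averages, and restrict it to the integers that lie in $A_p$ for each prime factor $p$ of a modulus $d$ composed of very small primes. Poisson summation then bounds $|A|$ by a sum over fractions $h/q$, where $|h|$ is small and $q$ is a product of primes in $\cP$. Square-root cancellation in $h$ would give $|A|\lap\sqrt{\varrho N}$, where $\varrho\le(1-\delta)^{\omega(d)}$ is the density of the restriction. This is false for the squares. We prove it when some of the $f_p$ have small correlation with all translates of $\chi_p$.

One application of Cauchy--Schwarz produces two moduli $Q_1,Q_2$ and a weight depending on $Q_1/Q_2$. We exchange a factor of $Q_1$ with a factor of $Q_2$, and view the result as a bilinear form on Farey fractions. The matrix of this form splits into small windows. Its entries depend on the squares of the exchanged factors, which serve as random labels, and the trace method (as in \cite{FK}) bounds the norm of a typical window. The argument needs most of the Fourier transforms to be bounded, which we arrange beforehand.

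It follows that $A$ correlates with translates $\chi_p(\cdot-s_p)$. Many of the $s_p$ turn out to be reductions of one rational number, and this produces the quadratics. Using only the primes in $\cP$ costs a bounded power of $K$, and we take $d$ large enough for $\varrho$ to outweigh this loss.

\section{A weighted moment}\label{sec:moment}
We use two forms of the large sieve \cite{Mon}. For $b_n$ supported on $M$ consecutive integers, the sum of $|\sum_nb_ne(n\xi)|^2$ over fractions $\xi\bmod1$ of denominator at most $Q$ is at most $(M+Q^2)\sum|b_n|^2$. Next, if a subset of $M$ consecutive integers misses at least $\eta p$ classes modulo each of $J$ primes $p\le2Z$, then its size is at most
\begin{equation}\label{eq:ls}
 2M\left(\frac{m}{\eta J}\right)^m\qquad\text{whenever }1\le m\le J\text{ and }(2Z)^m\le\sqrt M.
\end{equation}
This is the arithmetic large sieve restricted to products of $m$ of these primes.

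A \emph{test family} is a family $\ff=(f_p)_{p\in\cP}$ of real functions on $\F_p$ with $\E f_p=0$ and $\|f_p\|_2\le1$. Put
\[
 \ff(n)=\frac1Y\sum_{p\in\cP}f_p(n),\qquad \widetilde f_p=\sqrt Y\,\widehat f_p,
\]
so that $\|\widetilde f_p\|_2\le1$. The \emph{basic family} is $f_p=1_{A_p}-|A_p|/p$. It satisfies $\ff(a)\ge\delta/(2\log Y)$ for $a\in A$.

\begin{lemma}\label{lem:colour}
Let $m\le k_0$, $0<\theta\le1$ and $A'\subseteq A$. Let $\ff^{(1)},\ldots,\ff^{(m)}$ be test families with $\|f_p^{(i)}\|_\infty\le\theta\sqrt Y/\log N$ and $\ff^{(i)}\ge\theta$ on $A'$. There is a partition $\cP=\cP_1\cup\cdots\cup\cP_m$ such that at least half of the $a\in A'$ satisfy
\[
 F_i(a):=\frac1Y\sum_{p\in\cP_i}f_p^{(i)}(a)\ge\frac\theta{2m}\qquad(1\le i\le m).
\]
\end{lemma}

\begin{proof}
For a uniformly random partition, $F_i(a)$ has mean at least $\theta/m$ and variance at most $\theta^2/(m\log^2N)$. By Chebyshev's inequality, a given $a$ fails with probability at most $4m^2/\log^2N<1/2$.
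\end{proof}

Given $k$ disjoint subsets of $\cP$, called \emph{blocks}, the variable $q$ will run over products of one prime from each block. If $p\xi\in\Z_p$, let $[\xi]_p\in\F_p$ be the residue of $p\xi$. For functions $g_p$ on $\F_p$, put $g_q(\xi)=\prod_{p\mid q}g_p([\xi]_p)$. A function on $\Z/d\Z$ is evaluated at rationals of denominator prime to $d$ by reduction.

\begin{lemma}\label{lem:moment}
Let $d\ge1$ be a product of distinct primes in $(\sqrt{\log N},\log N]$, and let $d\le H\le N^{1/10}$. Put $W=\prod_{p\mid d}1_{A_p}$ and $\Omega=\widehat W$. Let $m$ be maximal with $d(2Y)^{2m}\le NH$, and assume the hypotheses of Lemma~\ref{lem:colour}. Then there are $k$ blocks, with $0\le2m-k\le\log H/\log Y$, and functions $g_p$ such that
\begin{equation}\label{eq:moment}
 |A'|\lap\theta^{-2m}\sqrt{\frac{Nd}H}\left(1+\frac{|S|}{Y^k}\right),\qquad
 S=\sum_q\sum_{0<|h|\le H}\Bigl(1-\frac{2N|h|}{dq}\Bigr)_+\Omega(h/q)\,g_q(h/q).
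\end{equation}
Each index $i$ supplies either two blocks on which $g_p(t)=\widetilde f_p^{(i)}(\bar dt)$, or one \emph{exceptional} block on which $g_p(0)=0$ and $|g_p|\le1$, or no block. If all $|f_p^{(i)}|\le1$, no block is exceptional.
\end{lemma}

\begin{proof}
The Fej\'er kernel $\phi(y)=(\sin\pi y/\pi y)^2$ has Fourier transform $(1-|\xi|)_+$. Since $W=1$ on $A$, Lemma~\ref{lem:colour} gives
\[
 |A'|\lap\theta^{-2m}\sum_{n\in\Z}\phi(n/2N)W(n)\prod_{i\le m}F_i(n)^2.
\]
The off-diagonal part of $F_i^2$ is four times the average of $F_i'F_i''$ over all partitions of $\cP_i$ into two blocks, where $F_i'$ and $F_i''$ are the two partial sums. For the diagonal part, write $f_p^2=\E f_p^2+\sqrt{2Y}f_p'$, so that $\E f'_p=0$ and $|\widetilde f_p'|\le1$. If all $|f_p^{(i)}|\le1$, we instead increase the diagonal part to $1/Y$.

Expanding gives $3^m$ averages of products, each with coefficient at most $4^mY^{k/2-m}$ and with $k$ factors of the form $Y^{-1}\sum_p(\cdots)$ over disjoint blocks. By Poisson summation and the Chinese remainder theorem, such a product contributes at most $4^m\cdot2NY^{-m}$ if $k=0$, and at most $4^m\cdot2NY^{-m-k}|S|$ otherwise. Here $S=0$ unless $d(2Y)^k\ge2N$, which gives the bound on $2m-k$. Finally, $NY^{-m}\lap\sqrt{Nd/H}$.
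\end{proof}

The gain from $W$ will enter through Parseval's identity:
\begin{equation}\label{eq:rho}
 \sum_{\tau\bmod d}|\Omega(\tau)|^2=\varrho:=\prod_{p\mid d}\frac{|A_p|}p\le(1-\delta)^{\omega(d)}.
\end{equation}

\section{Removing large Fourier coefficients}\label{sec:flat}
\subsection{Additive energy}
Let $E(A)$ be the number of solutions of $a_1+a_2=a_3+a_4$ in $A$.

\begin{lemma}\label{lem:energy}
We have $E(A)\le N^{3/2}\exp(-c\log N/L)$ for some $c=c(\delta)>0$.
\end{lemma}

\begin{proof}
For $\phi\ge0$ on $\F_p$, let $\Lambda(\phi)=\sum_{x_1+x_2=x_3+x_4}\prod_i\phi(x_i)$. Suppose that $\pi=\phi^{4/3}$ has sum $1$. Young's inequality gives $\Lambda(\phi)\le1$. By a theorem of Fournier \cite{Fou}, in the form \cite[Theorem~1.4]{ET}, if $\Lambda(\phi)=1-o(1)$ then $\phi$ is within $o(1)$, in the counting $\ell^{4/3}$ norm, of the normalized indicator of a coset of a subgroup. This is uniform in the group.

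Let $\sqrt{\log N}<p\le\log N$, and let $\phi$ be supported on $A_p$. Then $\pi$ is not close to uniform. If its entropy $\operatorname{Ent}(\pi)$ exceeds $\frac14\log p$, it is not close to a point mass either, so $\Lambda(\phi)\le e^{-c_1}$ for some $c_1=c_1(\delta)>0$. Put $\epsilon=c_1/L$. Whether or not the entropy exceeds $\frac14\log p$, we obtain
\[
 \Lambda(\phi)\le p^{\epsilon/4}e^{-\epsilon\operatorname{Ent}(\pi)}
 \le p^{\epsilon/4}\Bigl(\sum_x\phi(x)^{4/(3-\epsilon)}\Bigr)^{3-\epsilon},
\]
the last step being Jensen's inequality. The two outer terms are homogeneous, so their comparison needs no normalization.

If $A'\subseteq A$ has fibres $A'(x)$ modulo $p$, H\"older's inequality gives $E(A')\le\Lambda(\phi)$ with $\phi(x)=E(A'(x))^{1/4}$. Apply this successively to the primes in $(\sqrt{\log N},\frac14\log N]$, whose product is $d=N^{1/4+o(1)}$. Since $E(A(x))\le|A(x)|^3$,
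\[
 E(A)\le d^{\epsilon/4}\Bigl(\sum_{x\bmod d}|A(x)|^{3/(3-\epsilon)}\Bigr)^{3-\epsilon}
 \le d^{\epsilon/4}|A|^{3-\epsilon}\max_x|A(x)|^\epsilon.
\]
By \eqref{eq:ls} with the primes in $\cP$, we have $|A|\lap\sqrt N$ and $|A(x)|\lap\sqrt{N/d}$. Hence $E(A)\lap N^{3/2}d^{-\epsilon/4}$.
\end{proof}

\subsection{A family with bounded transforms}
\begin{proposition}\label{prop:flat}
There is an absolute constant $C_0$ such that, with $T_0=(\log N)^{C_0}$, some test family $\ff^\flat$ satisfies
\[
 |\widetilde f_p^\flat|\le T_0,\qquad \|f_p^\flat\|_\infty\le\sqrt Y/\log^2N,
\]
and $\ff^\flat(a)\ge1/\log N$ for all but $\sqrt N/K$ elements $a\in A$.
\end{proposition}

\begin{proof}
Split the Fourier expansion of the basic family according to the size of $|\widetilde f_p(t)|$. Let $f_p^\flat$ be the part where this is at most $T_0$. The rest consists of middle pieces, with $T<|\widetilde f_p(t)|\le2T$ for $T=2^iT_0\le\sqrt Y/T_0$, and one top piece containing the larger values. Every piece is a test family, and any part with $|\widetilde f_p(t)|>T_0$ has supremum at most $\sqrt Y/T_0$ by Parseval. There are $O(\log Y)$ pieces. So it suffices to show that $|A'|\le\sqrt N/K^2$ whenever a top or middle piece is at least $\theta=1/\log N$ on $A'\subseteq A$.

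\emph{The top piece.} We pass to additive energy, as in \cite[Section~3]{GH}. Apply Lemma~\ref{lem:colour} with $m=\lfloor\log N/(2\log2Y)\rfloor$. The product $\prod_iF_i$ has at most $(YT_0^2)^m$ frequencies, each with denominator at most $\sqrt N$ and coefficient at most $Y^{-m}$. Sum it over the good half of $A'$. H\"older's inequality and the large sieve give
\[
 |A'|\lap Y^{-m}(YT_0^2)^{3m/4}\bigl(3NE(A)\bigr)^{1/4}
 \le K^{O(C_0)}\sqrt N\exp\left(-\frac{c\log N}{4L}\right),
\]
which is more than enough.

\emph{A middle piece.} Put $\eta=T^{-2}$, so that $\eta Y\ge T_0^2$ and $1/\eta\ge T_0^2$. Apply Lemma~\ref{lem:moment} with $d=1$ and $H=K^{C_0/60}$. In $S$, fix $h$ and the primes from the exceptional blocks. Let $q'$ be the product of the other $k'=(1+o(1))k_0$ primes. The summand is at most $(2T)^{k'}$. It vanishes unless $q'/p\bmod p$ lies in a fixed set $E_p$ of size at most $\eta p$, for every $p\mid q'$. We count these $q'$.

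Let $j=\lfloor k'\log(\eta Y)/(50\log Y)\rfloor$. Group the blocks so that $q'=q_1q_2q_3$, where $q_1$ has $\lfloor k'/5\rfloor$ prime factors and $q_1q_2$ has $\lceil k'/2\rceil+j$. Drop the conditions at the primes of $q_3$, and sum over all integers $q_3$ with a Fej\'er weight. By Poisson summation, the number of $q_3$ is
\[
 \lap Y^{k'/2-j}\sum_{|l|\le(2Y)^{2j+1}}\ \prod_{p\mid q_1q_2}
 \Bigl|\widehat{1_{E_p}}\bigl(l\,(q_1q_2/p)^{-2}\bigr)\Bigr|.
\]
Each factor is at most $\eta$. For $l\ne0$, use this bound at the primes of $q_2$, and then extend $q_2$ to all integers of its size that are prime to $q_1$. At least $k'/8$ primes $p\mid q_1$ do not divide $l$. For each of them, Parseval shows that the factor has average at most $2\sqrt{\eta/p}\le2\eta(\eta Y)^{-1/2}$. The number of $q'$ is therefore
\[
 \lap Y^{k'}\eta^{k'/2+j}\bigl(1+Y^{2j}(\eta Y)^{-k'/16}\bigr)\lap Y^{k'}T^{-k'}\eta^j.
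\]
Since $\log(\eta Y)\log(1/\eta)/\log Y\ge\log T_0$, we have $\eta^j\le YT_0^{-k'/50}\le1/H$. Thus $S\lap Y^k$ and $|A'|\lap\sqrt NK^{-C_0/120}$. The implied exponent is independent of $C_0$, so a large $C_0$ completes the proof.
\end{proof}

\section{Square-root cancellation}\label{sec:trace}
\begin{proposition}\label{prop:trace}
There is an absolute constant $C_2$ with the following property. Let $d$ be squarefree with no prime factor in $\cP$, let $H\ge\max\{d,K\}$, and put $r=\lceil\log H/\log K\rceil$. Take $k$ blocks, where $k_0/2\le k\le2k_0$, and functions $g_p$ with $g_p(0)=0$ and $\|g_p\|_2\le1$. Suppose that
\[
 \|\widehat{g_p}\|_\infty\le\beta,\qquad\|\widehat{g_p\chi_p}\|_\infty\le\beta
\]
on $\ell$ of the blocks, called \emph{special}, and that $|g_p|\le T_0$ on the others. Suppose also that
\begin{equation}\label{eq:sizes}
 H^{C_2r^2}\le Y^\ell\le N^{1/(C_2r)},\qquad(3\beta)^{\ell/4}\le1/H.
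\end{equation}
Let $|\alpha_h|\le1$ and $1\le D\le H$, and let $\Omega$ be any function on $\Z/d\Z$ with $|\Omega|\le1$ and $\|\Omega\|_1\le D/H$. Then
\[
 S:=\sum_q\sum_{0<|h|\le H}\alpha_h\,\Omega(h/q)\,g_q(h/q)\lap Y^k\sqrt D.
\]
\end{proposition}

The proof occupies Sections~\ref{sub:cs}--\ref{sub:walks}.

\subsection{Eliminating a modulus}\label{sub:cs}
Group the blocks so that $q=wPQ$. Here $w$ uses the special blocks and $3\ell$ others, while $P$ and $Q$ use $k_P$ and $k_Q$ blocks, with $H^8\le Y^{k_Q-k_P}\le H^8Y^2$. By \eqref{eq:sizes}, $k_P,k_Q\ge k/3$.

The factor $g_P(h/q)$ depends only on $w$, $P$ and the class $h/Q\bmod P$, and vanishes unless this class is a unit. Apply Cauchy--Schwarz in these three variables. Then extend $P$ to all integers in $I=[Y^{k_P},(2Y)^{k_P}]$ that are prime to $dw$. This gives $|S|^2\lap Y^{4\ell+2k_P}\Sigma$, where
\[
 \Sigma=\sum\alpha_{h_1}\overline{\alpha_{h_2}}\,\Omega(\xi_1)\overline{\Omega(\xi_2)}\,
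 \Psi_w(\xi_1,\xi_2)\,g_{Q_1}(\xi_1)\overline{g_{Q_2}(\xi_2)}.
\]
Here $\xi_j=h_j/(wPQ_j)$ and $\Psi_w(\xi_1,\xi_2)=g_w(\xi_1)\overline{g_w(\xi_2)}$. The sum is over $w,Q_1,Q_2,h_1,h_2$, $P\in I$ and $h\in\Z$ with
\[
 h_1Q_2-h_2Q_1=hP,\qquad(P,dwh_1h_2Q_1Q_2)=1.
\]
We must show that $\Sigma\lap Y^{4\ell+2k_Q}D$. Note that $|h|\le R_0:=KH^9$. We may assume $(h_j,wQ_j)=1$, and then $(h,Q_1)=(h,Q_2)=(Q_1,Q_2)$.

First consider the terms with $|h|<H^6$ or $(h,wQ_1)>H^3$. By symmetry we may replace $|\Psi_w|$ by $|g_w(\xi_1)|^2$. Given $w,P,Q_1,h_1$, there are $\lap H^7$ choices of $(h_2,h)$, and these determine $Q_2$. Also $\sum_{P\in I}|g_w(\xi_1)|^2\lap Y^{k_P}$, since $I$ is longer than $w$. So these terms contribute $\lap Y^{4\ell+k_P+k_Q}H^8\le Y^{4\ell+2k_Q}$.

Sort the other terms by the set of blocks containing the prime factors of $n=(h,w)$. It suffices to treat the sum $\Sigma'$ belonging to one such set, of size $k_n$ say. As $n\le H^3$, we have $k_n\le\ell/2$. Divide the remaining blocks of $w$ as equally as possible to write $w=nss'$, with all remaining special blocks in $s$. Thus $Y^\ell\le s,s'\le(2Y)^{2\ell}$. Fix $20\ell$ blocks of $Q$, and write $Q_1=vu'$ and $Q_2=v'u$, where $u$ and $u'$ come from these blocks. Now exchange $u$ and $u'$ by setting
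\[
 b=suv,\qquad b'=s'u'v'.
\]
There is a number $B\ge N^{1/6}$ such that always $B/K\le b,b'\le B/2$, and $B^2\lap Y^{4\ell-k_n+2k_Q}$. Our goal becomes
\begin{equation}\label{eq:goal}
 Y^{-k_n}\Sigma'\lap B^2D.
\end{equation}
From now on we write $h$ for $h/n$ and $P$ for $Pn$. Then $\xi_1-\xi_2=h/(bb')$.

\subsection{A matrix on Farey fractions}
A \emph{row} is a primitive vector $(a,b)\in\Z^2$ with $B/K\le b\le B/2$ and $(b,d)=1$, together with a \emph{label} $(s,u)$ such that $su\mid b$. Here $s$ and $u$ come from their blocks, but $b/(su)$ is arbitrary. A \emph{column} is defined in the same way, with $a',b',s',u'$. For a row, a column, and $0<|h_1|,|h_2|\le H$, put
\[
 h=ab'-a'b,\quad Q_1=\frac{bu'}{su},\quad Q_2=\frac{b'u}{s'u'},\quad
 P=\frac{h_1Q_2-h_2Q_1}h,\quad\xi_j=\frac{h_j}{ss'PQ_j}.
\]
Call $(h_1,h_2)$ \emph{admissible} if the following conditions hold.
\begin{enumerate}
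\item[(A1)] $H^3\le|h|\le R_0$, and $P$ is integral.
\item[(A2)] $(PQ_1Q_2,dss')=(hh_1h_2,ss')=1$.
\item[(A3)] Every prime $p\mid(h,Q_1Q_2)$ divides each of $Q_1,Q_2$ exactly once, and $p\nmid Ph_1h_2$. Modulo $\Z_p$, we have $\xi_1\equiv a/b$ if $p\nmid u'$, and $\xi_1\equiv-a'/b'$ if $p\mid u'$.
\end{enumerate}
For $n$ from its blocks, let $\zeta_n=\alpha_{h_1}\overline{\alpha_{h_2}}Y^{-k_n}\Psi_{ns'}(\xi_1,\xi_2)$ if
\[
 P/n\in I\cap\Z,\quad(n,Q_1Q_2P/n)=(P,h_1h_2)=1,\quad n|h|\ge H^6,\quad n(h,Q_1)\le H^3,
\]
and let $\zeta_n=0$ otherwise. Since $|g_p|^2\le p$, we have $\sum_n|\zeta_n|\lap1$.

For an admissible pair, $([\xi_1]_p,[\xi_2]_p)_{p\mid s}$ lies in
\[
 \Delta_s=\prod_{p\mid s}\{(t_1,t_2)\in\F_p^2:t_1t_2(t_1-t_2)\ne0\}.
\]
Its difference $t_1-t_2$ is $[a/b]:=([a/b]_p)_{p\mid s}$, which depends only on the row. For functions $\Phi_s$ on $\Delta_s$, define matrices with entries
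\[
 M[\Phi]=\sum_{h_1,h_2}\sum_n\zeta_n\,\Omega(\xi_1)\overline{\Omega(\xi_2)}\,\Phi_s(\xi_1,\xi_2),\qquad
 M^+[\Phi]=\sum_{h_1,h_2}|\Omega(\xi_1)\Omega(\xi_2)\Phi_s(\xi_1,\xi_2)|,
\]
where the sums are over admissible pairs. We claim that
\begin{equation}\label{eq:bilinear}
 Y^{-k_n}\Sigma'=\sum_{\text{rows},\ 0\le a<b}\ \sum_{\text{columns}}V\,M[\Psi]\,V'.
\end{equation}
Here $V=g_v(a/b)\overline{g_u(-a/b)}$ and $V'=\overline{g_{v'}(a'/b')}g_{u'}(-a'/b')$, taken to be zero unless $v=b/(su)$, respectively $v'=b'/(s'u')$, comes from its blocks. In particular $V,V'\lap1$.

Indeed, a term of $\Sigma'$ determines $a/b\in[0,1)$ by requiring it to agree modulo $\Z_p$ with $\xi_1-\xi_2$, $\xi_1$, $-\xi_2$ at the primes of $s$, $v$, $u$, respectively. Then $a'/b'=a/b-h/(bb')$ agrees with $\xi_2-\xi_1$, $\xi_2$, $-\xi_1$ at the primes of $s'$, $v'$, $u'$, and (A1)--(A3) hold. Conversely, take a nonzero term on the right of \eqref{eq:bilinear}. A prime dividing $P$ and one $Q_j$ would divide both, and hence $h$, contrary to (A3). So we have a term of $\Sigma'$. The required agreements follow from $\xi_1-\xi_2=a/b-a'/b'$, together with (A3) at the primes of $(Q_1,Q_2)$. This proves \eqref{eq:bilinear}.

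In each entry, at most one admissible pair has some $\zeta_n\ne0$. For if there were two, then $h_1h_2'-h_1'h_2$ would be divisible by $|h|/(h,Q_1)\ge H^3$, and so would vanish. The pairs would then give the same reduced fractions $h_1/P$ and $h_2/P$, and would coincide. Hence, entrywise,
\begin{equation}\label{eq:entry}
 M[\Phi]\lap M^+[\Phi],\qquad M[\Phi]\lap\sup|\Phi|,\qquad|M[\Phi]|^2\lap M^+[\Phi^2].
\end{equation}

We next decompose $\Psi_s$. For $p\mid s$, let $\Pi_p$ average the $p$-coordinate over the pairs with given $t_1-t_2$ and given $\chi_p(t_1t_2)$. If $p$ is special, Parseval shows that the autocorrelations of $g_p$ and of $g_p\chi_p$ have $L^2$ norm at most $\beta$. Hence $\|\Pi_p\Psi_p\|_1\le3\beta$. Put
\[
 \Pi^*=\sum_{|J|\ge\ell/4}\ \prod_{p\in J}(1-\Pi_p)\prod_{p\mid s,\ p\notin J}\Pi_p,
\]
where $J$ runs over sets of prime factors of $s$. This operator has norm $\lap1$ on $L^1$, $L^2$ and $L^\infty$. Since $s$ has at least $\ell/2$ special prime factors, $\|(1-\Pi^*)\Psi_s\|_1\lap(3\beta)^{\ell/4}\le1/D$. Also $\|\Psi_s\|_2\lap1$.

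Let $\langle\Phi_s\rangle(t)$ denote the mean of $|\Phi_s|$ over the elements of $\Delta_s$ with difference $t$. Set
\[
 \Psi_s^*=\Pi^*(\Psi_s1_{|\Psi_s|\le D}),\qquad\sigma_s^2=1+\langle(\Psi_s^*)^2\rangle,\qquad
 \Gamma_s=\Psi_s^*/\sigma_s,\qquad\Theta_s=\Psi_s-\Psi_s^*.
\]
Then $\Psi=\sigma\Gamma+\Theta$, and
\begin{equation}\label{eq:split}
 \|\sigma_s\|_2\lap1,\qquad\Gamma_s\lap D,\qquad\langle\Gamma_s^2\rangle\le1,\qquad\|\Theta_s\|_1\lap1/D.
\end{equation}
Moreover, $\Gamma_s$ is a sum of $\lap1$ functions of size $\lap D$, each annihilated by $\Pi_p$ for at least $\ell/4$ primes $p\mid s$.

\subsection{Windows}
Let $\cC$ be the set of primitive vectors $\bc=(c_1,c_2)$ in the region $0\le c_1<c_2$, $B\le c_2\le2B$. For each of them choose $a_1,a_2$ with $a_1c_2-a_2c_1=1$. Thus $\bc$ corresponds to the fraction $a_2/c_2\bmod1$. Put $R=3KR_0$. A \emph{site} is a primitive $x\in\Z^2$ with $|x_1|\le R$ and $|x_2|\le2R$, and we attach to it the vector
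\[
 (a,b)=(a_1x_1+a_2x_2,\ \bc\cdot x).
\]
A labelled site is \emph{present} if it gives a row or column. These rows and columns form the \emph{window} of $\bc$, and $M_\bc$ and $M_\bc^+$ denote the corresponding submatrices. Note that $h=\det(x,x')$ and $x_1=ac_2-ba_2$. A window has at most $2R+1$ occupied sites, each with $\lap1$ labels.

Up to integer translation of $a/b$, each row lies in $\lap R$ windows, since $x_1$ determines $c_2\bmod b$. In the other direction, each prime value $x_1\le R_0$ allows two values of $c_2$ differing by $b$, and at least one of them makes $(a_2,c_2)$ primitive. The resulting window contains every column adjacent to the row, because $bx_1'=b'x_1-c_2h$. So each row lies, with all its neighbours, in at least $R/K^2$ windows. By \eqref{eq:split}, the sum of $|\sigma V|^2$ over the rows with $0\le a<b$ is $\lap B^2$. Now \eqref{eq:bilinear} and Cauchy--Schwarz give
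\begin{equation}\label{eq:windows}
 Y^{-k_n}\Sigma'\lap B^2\bigl(\E_\cC\|M_\bc[\Gamma]\|^2\bigr)^{1/2}
 +\frac{B^2}R\,\E_\cC\sum_{\text{entries}}M_\bc^+[\Theta],
\end{equation}
where $\|\cdot\|$ is the operator norm.

We compute these averages in a product model. Choose independently a uniform point $\bc_\infty$ of the real region above, and Haar-uniform primitive vectors $\bc_p\in\Z_p^2$. Inequalities for $b,b',P$ are read from $\bc_\infty$. Divisibility and residues at $p$, including $a/b\bmod\Z_p$, are read from $\bc_p$. Write $\E$ for expectation in this model.

Once sites, labels and the variables $h_1,h_2,n$ are fixed, a product of at most $2r$ entries is the indicator of a convex polygon times a periodic function of $\bc$. The period, the size of this function, and the number of choices are all $Y^{O(r\ell)}$. By M\"obius inversion, primitive vectors in a convex subset of $[0,2B]^2$ are equidistributed among the primitive classes to any modulus, with error $O(B\log B)$ per class. By \eqref{eq:sizes}, replacing $\E_\cC$ by $\E$ in any of the sums below therefore changes it by at most $1$.

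In the model, $p\mid\bc_p\cdot x$ has probability $1/(p+1)$. If this happens at two sites, then $p$ divides their determinant. Also, if we condition on $\bc_p$ for $p$ in a set $\cS$ with $\prod_{p\in\cS}p\le N$, then the expected number of labels present at a given site is at most
\begin{equation}\label{eq:labels}
 2\prod_{\text{blocks }\mathcal Q}(|\cS\cap\mathcal Q|+1)\lap1.
\end{equation}

\subsection{Counting neighbours}
\begin{lemma}\label{lem:step}
Fix a labelled site $x$. Let $\cS$ be a set of primes, of product at most $N$, containing the prime factors of $d$ and of the label. Condition on $\bc_\infty$ and on $\bc_p$ for $p\in\cS$. Sum $M^+[\Phi]$ over all labelled sites $x'$ of the opposite kind for which the primes $p\in\cS$ dividing $\bc_p\cdot x'$ have product at most $Y^{\ell/2}$. The expectation of this sum is $\lap D^2\langle\Phi_s\rangle([a/b])$ if $x$ is a row, and $\lap D^2\sup\langle\Phi\rangle$ if $x$ is a column.
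\end{lemma}

A row with $(s,b/s)>1$ has no admissible pairs, and for it the bound is read as zero.

\begin{proof}
We may assume that $x$ is present. Fix $x'$ with $H^3\le|h|\le R_0$, and condition also on $\bc_p$ for $p\mid h$. Write the new label as $(s_0z_1,u_0z_2)$, where $s_0u_0$ collects the primes already conditioned on. There are $\lap1$ choices for $s_0,u_0$, and presence requires $s_0u_0\le Y^{\ell/2}R_0$. The label is then present with probability at most $1/(z_1z_2)$. Each $z_j$ lies in an interval $[Z_j,2^kZ_j]$, with $Z_1\ge d|h|$ and $Z_2\ge d|h|s$.

We retain only the admissibility conditions at primes dividing $dhs$. Put
\[
 \lambda=\frac{Q_1}{Q_2}=\frac{bs'u'^2}{b'su^2},\qquad
 \gamma=\frac{h_1-h_2\lambda}h=\frac P{Q_2}.
\]
Then
\begin{equation}\label{eq:ratio}
 \xi_1=\frac{h_1}{bb'\gamma},\qquad\xi_1-\xi_2=\frac h{bb'},\qquad\frac{\xi_2}{\xi_1}=\frac{h_2}{h_1}\lambda.
\end{equation}
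Admissibility forces $(s,dh)=1$, and makes $\lambda$ a unit at every prime dividing $dhs$.

First fix $z_1$ and $\bc_p$ for $p\mid z_1$, and extend $z_2$ to all integers in its interval that are prime to $dhs$. At a cost $\lap1$, the sum becomes an average over units modulo $dhs$. As $z_2$ varies modulo $s$, \eqref{eq:ratio} shows that each element of $\Delta_s$ with difference $[a/b]$ occurs at most $2^{\omega(s)}$ times. So $|\Phi_s|$ may be replaced by $\langle\Phi_s\rangle([a/b])$, or by its supremum if the row is the new vertex. Next extend $z_1$ to all integers in its interval that are prime to $dh$. Since $\lambda$ is proportional to $z_1^{\pm1}$, it becomes a uniform unit modulo $dh$.

For any class $y\bmod dh$, the expected number of $h_2$ with $h_2\lambda\equiv y$ is at most $2H/\varphi(d|h|)$. Indeed, $h_2$ must be a multiple of $g=(y,dh)$, and the probability is then at most $1/\varphi(d|h|/g)$. For an admissible pair, $h_2\lambda\bmod dh$ is determined by $h_1$ and the unit $\gamma\bmod d$. This is because at a prime $p\mid h$ with $p\nmid d$, the class of $\gamma$ modulo $\Z_p$ is prescribed, by (A1) if $p\nmid Q_1Q_2$ and by (A3) otherwise. For each unit $\gamma\bmod d$, the number $\xi_1$ falls in a given class modulo $d$ for at most $3H/d$ values of $h_1$. Thus, apart from the factor involving $\Phi$, the site $x'$ contributes
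\[
 \lap\frac{H^2}{d|h|}\sum_{\tau'\bmod d}|\Omega(\tau')\Omega(\tau'-\tau)|,\qquad\tau=\frac h{bb'}\bmod d.
\]

The sites $x'$ with a given $\tau$ lie in a lattice of index $d$. Those with $|h|\le H'$ and $0<\bc_\infty\cdot x'\le B$ lie in a centred parallelogram of area at most $4KH'$. No two of them are proportional, so ordering them by angle shows that there are $O(1+KH'/d)$ of them. Since $|h|\ge d$, the sum of $1/|h|$ over these sites is $\lap1/d$. Summing over $\tau$ gives $\lap H^2\|\Omega\|_1^2\le D^2$.
\end{proof}

Apply the lemma to each row, with $\Phi=\Theta$ and with $\cS$ the set of prime factors of $dsu$. The restriction on $x'$ holds for all its neighbours. Multiplying $\bc_p$ by a unit $z$ multiplies $[a/b]_p$ by $z^{-2}$. So, given presence, $\langle\Theta_s\rangle([a/b])$ has mean at most $2^{\omega(s)}\|\Theta_s\|_1\lap1/D$. The expected number of rows in a window is $\lap R$. Hence the second term in \eqref{eq:windows} is $\lap B^2D$.

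\subsection{Closed walks}\label{sub:walks}
Write $M=M_\bc[\Gamma]$. Since $R^{1/r}\lap1$, the goal \eqref{eq:goal} will follow from
\begin{equation}\label{eq:trace}
 \E_\cC\operatorname{tr}(MM^*)^r\le R^2K^{O(r)}D^{2r}.
\end{equation}
Expand the trace over closed walks of length $2r$. Distinct occupied sites are not proportional, because $b>0$. We separate the walks according to their sites alone.

\emph{Case 1: every unordered pair of sites used as a step is used at least twice.}
There are at most $(2r)^{2r}\le K^{O(r)}$ patterns of coincidences among the sites. Fix one, and choose a spanning tree of the resulting graph, with $j\le r$ edges. Recall that in a window each site has $\lap1$ labels. By \eqref{eq:entry} and \eqref{eq:split}, the contribution is at most $K^{O(r)}D^{2r-2j}$ times
\[
 \sum_{\text{embeddings of the tree}}\ \prod_{\text{edges}}\ \sum M_\bc^+[\Gamma^2].
\]
The inner sum is over the labels at both ends of the edge and over its two orientations. The embedded sites are pairwise nonproportional.

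Pass to the product model, and consider a leaf $x'$ attached to $x$. Fix the other sites and the labels on the other edges. Let $\cS$ consist of the primes dividing $d$, these labels, or the determinants of those edges. The factors from the other edges depend only on $\bc_\infty$ and on $\bc_p$ for $p\in\cS$. Summing over the label at $x$ costs $\lap1$ by \eqref{eq:labels}, and we add its primes to $\cS$. If all these labels are present, a prime $p\in\cS$ dividing $\bc_p\cdot x'$ must divide $d$ or one of $O(r)$ nonzero determinants. Such primes have product at most $H^{O(r)}\le Y^{\ell/2}$. So Lemma~\ref{lem:step} removes the leaf at a cost $\lap D^2$. After $j$ steps we are left with $O(R^2)$ choices for the last site. This gives the bound in \eqref{eq:trace}.

\emph{Case 2: some pair $\{x,x'\}$ is used exactly once.}
Let $x$ be the row in this step, and work in the product model. Fix all the sites, and the variables $h_1,h_2,n$ at every step. There are $H^{O(r)}$ choices. Let $G$ be the product of $d$, of all the numbers $h_1h_2n$, and of the determinants of all pairs of distinct sites, so that $|G|\le H^{O(r^2)}$. Condition on $\bc_\infty$ and on $\bc_p$ for $p\mid G$.

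A \emph{decoration} of a site $y$ consists of a label for each visit to $y$, and of vectors $\bc_p$ with $p\mid\bc_p\cdot y$ for the primes $p\nmid G$ in those labels. Let $\mathcal Z_y$ be this set of primes. Let $\mu_y$ be the measure on decorations given by counting measure on labels and Haar measure on vectors. As in \eqref{eq:labels}, its total mass is at most $K^{O(r)}$. Requiring one of the labels to contain a given factor $z$ prime to $G$ reduces this bound to $K^{O(r)}/z$. Our expectation is the integral of the product of the step weights against $\prod_y\mu_y$, subject to the sets $\mathcal Z_y$ being disjoint. Each step weight depends only on the decorations at its ends.

Fix the decorations away from $x$ and $x'$. For a uniformly random $\mathcal T\subseteq\cP$,
\[
 1_{\mathcal Z_x\cap\mathcal Z_{x'}=\emptyset}
 =2^{|\mathcal Z_x|+|\mathcal Z_{x'}|}\,\mathbb P(\mathcal Z_x\subseteq\mathcal T,\ \mathcal Z_{x'}\cap\mathcal T=\emptyset).
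\]
Once $\mathcal T$ is fixed, the only factor involving both decorations is the weight $\mathcal K$ of our step. Up to a factor $H^{O(r^2)}$, it therefore suffices to bound
\begin{equation}\label{eq:single}
 \int\Bigl|\int\phi\,\mathcal K\,d\mu_x\Bigr|\,d\mu_{x'},
\end{equation}
where $|\phi|\le1$ and $\phi$ depends only on the decoration of $x$.

Let $(s,u)$ and $(s',u')$ be the labels of the step. Write $u'=u_0z$ with $u_0=(u',G)$. The decoration of $x'$ enters $\mathcal K$ only through $z$, $u_0$, $s'$ and $(\bc_p)_{p\mid s'}$. Fix the last three. Then $z\in[Z,2^kZ]$ for some $Z\ge Y^{19\ell}$, and each value of $z$ has weight at most $K^{O(r)}/Z$.

Let $G_0=dhh_1h_2n$, formed from the variables of this step. We may assume that $(s,G_0)=1$. The formula for $\mathcal K$ makes sense for every integer $z$ prime to $G_0ss'$, and we extend it by zero to the others. As a function of $z$, it is the product of three factors:
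\begin{itemize}
\item the indicator of $O(1)$ intervals, coming from $P/n\in I$;
\item a function of period $G_0^3s'$ and size $\lap1$;
\item the function $\Gamma_s(\xi_1,\xi_2)$, of period $s$, read as zero where (A2) fails at $s$.
\end{itemize}
By \eqref{eq:ratio}, as $z$ varies modulo $p\mid s$, the difference $[\xi_1-\xi_2]_p$ stays fixed while $\xi_2/\xi_1$ is proportional to $z^2$. So the pair $([\xi_1]_p,[\xi_2]_p)$ covers one of the classes averaged by $\Pi_p$ exactly twice. Any summand of $\Gamma_s$ annihilated by $\Pi_p$ therefore has sum zero over $z\bmod p$.

Apply Cauchy--Schwarz in $z$, and sum over all integers in $[Z,2^kZ]$. This gives two decorations of $x$, with moduli $s$ and $\tilde s$. If these share fewer than $\ell/4$ primes, then each summand of $\Gamma_s$ is annihilated by some $\Pi_p$ with $p\nmid\tilde sG_0s'$. Complete periods then cancel, and the sum over $z$ is at most $H^{O(1)}s\tilde ss'\le Y^{7\ell}$. The remaining pairs of decorations have mass at most $H^{O(r^2)}Y^{-\ell/4}$. Hence \eqref{eq:single} is at most $H^{O(r^2)}Y^{-\ell/8}$. By \eqref{eq:sizes}, the whole of Case~2 contributes $O(1)$ if $C_2$ is large. This proves \eqref{eq:trace}, and with it Proposition~\ref{prop:trace}.\qed

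\subsection{Families without quadratic bias}
\begin{corollary}\label{cor:generic}
Fix $c_0>0$, put $\beta=Y^{-c_0/L^2}$, and let $C_1$ be large in terms of $\delta$ and $c_0$. Let $\ff^\circ$ be a test family with $\|f_p^\circ\|_\infty\le2/\beta$ and $|\E_nf_p^\circ(n)\chi_p(n-s)|\le\beta$ for all $p$ and $s$. Then $\ff^\circ(a)\ge1/\log N$ for at most $2\sqrt N/K$ elements $a\in A$.
\end{corollary}

\begin{proof}
Let $A'$ be the set of $a\in A$ at which both $\ff^\circ$ and $\ff^\flat$ are at least $1/\log N$. By Proposition~\ref{prop:flat}, it suffices to show that $|A'|\le\sqrt N/K$. Let $d$ be the product of the first $\lceil C_3\log K\rceil$ primes above $\sqrt{\log N}$, and let $H=d^2$. Then $\log H\asymp C_3L\log K$ and $r\ll C_3L$. Apply Lemma~\ref{lem:moment}, using $\ff^\circ$ for $\ell_0=\lceil C_4L^2\log H/\log Y\rceil$ indices and $\ff^\flat$ for the rest.

The number $\ell$ of nonexceptional blocks coming from $\ff^\circ$ lies between $\ell_0$ and $2\ell_0$. They are special, by Fourier inversion and the evaluation of Gauss sums. If $C_4$ is large in terms of $C_3$ and $c_0$, the first and last inequalities in \eqref{eq:sizes} hold. The remaining one holds for large $C_1$, since
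\[
 r\ell\log Y\ll_{C_3,C_4}L^4\log K=C_1^{-1}\log N.
\]

To separate the variables in \eqref{eq:moment}, use
\[
 (1-\xi)_+=\frac1{2\pi i}\int_{\Re z=1/\log N}\frac{\xi^{-z}}{z(z+1)}\,dz.
\]
We take $\alpha_h=|h|^{-z}$ and absorb $(p/2Y)^z$ into $g_p$, at a cost $O(L)$. Next split $\Omega$ into the level sets $2^{-j-1}<|\Omega|\le2^{-j}$. By \eqref{eq:rho}, such a set has $\nu\le\min\{d,4^{j+1}\varrho\}$ elements. Proposition~\ref{prop:trace}, with $D=\nu H/d$, bounds its contribution by $\lap2^{-j}Y^k\sqrt{\nu H/d}$. Summing over $j$ gives $S\lap Y^k\sqrt{\varrho H/d}$. Thus $|A'|\lap\sqrt{N/d}+\sqrt{\varrho N}$. Since $1/d\le\varrho\le K^{-\delta C_3}$, a large $C_3=C_3(\delta)$ finishes the proof.
\end{proof}

\section{From quadratic characters to quadratics}\label{sec:quad}
\begin{lemma}\label{lem:kernels}
Let $\exp(L^2)\le Z\le M\le N^2$, and let $\varepsilon_p\in\{0,\pm1\}$. At most $M^{1/100}$ squarefree integers $\kappa$ with $0<|\kappa|\le M$ satisfy $\sum_{Z<p\le2Z}\varepsilon_p\chi_p(\kappa)\ge Z^{0.999}$.
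\end{lemma}

\begin{proof}
Suppose that there are $J$ of them. Choose $m$ with $M^3\le Z^m\le M^4$, and put $Q=(2Z)^m$. For $\kappa\ne\kappa'$, the symbol $(\frac{\kappa\kappa'}q)$ on odd $q$ is a nonprincipal character of modulus at most $4M^2$. Taking $m$th powers and using Cauchy--Schwarz, we get
\[
 JZ^{0.999m}\le m!\sum_{q\le Q,\ q\text{ odd}}\Bigl|\sum_\kappa\Bigl(\frac\kappa q\Bigr)\Bigr|
 \le m!\,Q^{1/2}(QJ+4M^2J^2)^{1/2}.
\]
Since $2^mm!=M^{o(1)}$, this gives $J^2\le M^{0.009}(J+4J^2/M)$, and the lemma follows.
\end{proof}

The quadratics we find have the form
\begin{equation}\label{eq:psi}
 \psi(y)=\frac{\kappa y^2+l}j,\qquad\kappa\text{ squarefree},\quad(j,l)=1,\quad1\le j\le N^{0.01},\quad|l|\le N^{3/2}.
\end{equation}

\begin{proposition}\label{prop:quad}
There is a constant $c_0=c_0(\delta)>0$, independent of $C_1$, such that the following holds with $\beta=Y^{-c_0/L^2}$. If $A'\subseteq A$, $|A'|\ge\sqrt N/K$, and
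\[
 \sum_{p\in\cP}\max_s|\E_{a\in A'}\chi_p(a-s)|\ge\frac{\beta Y}{\log N},
\]
then $|A'\cap\psi(\Z)|\ge N^{0.47}$ for some $\psi$ as in \eqref{eq:psi}.
\end{proposition}

\begin{proof}
Put $K_1=N^{c_0/L^2}\ge K$ and $\theta=\beta^2$. Call $p$ \emph{biased} if its maximum is at least $\theta$. For biased $p$, choose $f_p=\pm\chi_p(\cdot-s_p)$ attaining the maximum, and let $f_p=0$ otherwise. Then $\E_{A'}\ff\ge2\theta$, so $\ff\ge\theta$ on at least $\theta|A'|$ elements of $A'$.

Let $d$ be the product of the first $\lceil C_5\log K_1\rceil$ primes above $\sqrt{\log N}$. Put $H=d^{C_6}$ and $r=\lceil\log H/\log K_1\rceil$, where $C_5=C_5(\delta)$ and the integer $C_6$ are large. Since $r\log H\ll(C_5C_6)^2c_0\log N$, we can choose $c_0$ so that $H^{100r}\le N$. Lemma~\ref{lem:moment} and the evaluation of Gauss sums give
\begin{equation}\label{eq:large}
 Y^{-k}\sum_q|T_q|\ge K_1^{-O(1)}\sqrt{H/d},\qquad
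 T_q=\sum_{1\le h\le H}\Bigl(1-\frac{2Nh}{dq}\Bigr)_+\Omega(h/q)\Bigl(\frac hq\Bigr)e(h\vartheta_q).
\end{equation}
Here $q$ is composed of biased primes, $s_q\equiv s_p\pmod p$ for $p\mid q$, and $\vartheta_q=-\bar ds_q/q$. All $O(1)$ exponents in this proof are absolute. Write $h=nuy^2$, where $u\mid d$ and $n$ is squarefree and prime to $d$.

\emph{Step 1: small $y$ contribute little.} Fix $y\le\sqrt H/d^3$. The cutoff in $T_q$ is an average of sharp cutoffs. So the contribution of $y$ is at most $\max|\sum_nb_n(\frac nq)|+O(1/H)$, where
\[
 b_n=\sum_{u\mid d}\varepsilon(u)\,1_{nuy^2\le H'}\,\Omega(cnuy^2)\,e(nuy^2\vartheta).
\]
The maximum is over multiplicative signs $\varepsilon(u)$, integers $H'\le H$, units $c\bmod d$, and $\vartheta\in H^{-3}\Z/\Z$. There are at most $H^6$ choices.

For each choice, take the $2r$th moment over all odd $q\le(2Y)^k$. The terms in which $n_1\cdots n_{2r}$ is not a square contribute $O(H^{4r}/\sqrt N)$ to the mean. The others are controlled by Bonami's inequality \cite{Bon}, which states that for squarefree $n_i$,
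\[
 \sum_{n_1\cdots n_{2r}=\square}\prod_i|b_{n_i}|\le U^r,\qquad U=\sum_n(2r)^{\omega(n)}|b_n|^2.
\]
Hence $y$ contributes at most $K_1^{O(1)}(\sqrt U+1/H)$ to the left side of \eqref{eq:large}.

To bound $U$, take $g\le\sqrt H/y$ prime to $d$, and sum $|b_n|^2$ over all multiples $n$ of $g$ that are prime to $d$. A pair $u,u'$ gives the sum of a linear phase times a $d$-periodic function $\phi$, over at most $H/(gy^2\sqrt{uu'})$ consecutive integers. This last quantity is at least $d^2$. By Fourier expansion, the sum is therefore $\ll\|\widehat\phi\|_\infty H/(gy^2\sqrt{uu'})$. Now $\|\widehat\phi\|_\infty/\sqrt{uu'}$ factors over $p\mid d$. Write $\varrho_p=|A_p|/p$. For $p\nmid y$, the local factor is at most
\[
 (\varrho_p-\varrho_p^2)/p,\qquad\varrho_p/p^{3/2},\qquad\varrho_p^2/p,
\]
according as $p$ divides neither, one, or both of $u,u'$. The four cases sum to $(\varrho_p/p)(1+2/\sqrt p)$. For $p\mid y$ they sum to at most $4\varrho_p$. Since $\prod_{p\mid d}(1+2/\sqrt p)\lap1$, we get
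\[
 \sum_{g\mid n,\ (n,d)=1}|b_n|^2\lap\frac{\varrho H}{dgy^2}\prod_{p\mid(d,y)}4p.
\]
A squarefree $n$ has a divisor $g\le\sqrt n$ with $\omega(n)\le2\omega(g)+1$. Also, the sum of $(2r)^{2\omega(g)}/g$ over squarefree $g\le H$ is $\exp(O(r^2L))\lap1$. So $U$ obeys the last bound with $g=1$. Summing over $y$, we find that the terms with $y\le\sqrt H/d^3$ contribute at most $K_1^{O(1)}\sqrt{\varrho H/d}$. As $\varrho\le K_1^{-\delta C_5}$, this is negligible in \eqref{eq:large} when $C_5$ is large.

\emph{Step 2: a common centre.} The remaining terms have $v=nu<d^6$. So for at least $Y^kd^{-O(1)}$ moduli $q$, there is a $v<d^6$ whose sum over $y>\sqrt H/d^3$ has size at least $\sqrt Hd^{-O(1)}$. Remove the condition $(y,q)=1$ by M\"obius inversion, fix $y\bmod d$, and sum by parts. We obtain a progression in $[1,\sqrt H]$, of difference at most $d^{O(1)}$, on which $|\sum_ye(vy^2\vartheta_q)|\ge\sqrt Hd^{-O(1)}$.

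Weyl's inequality \cite[Lemma~4.4]{GT} states that if $|\sum_{n\le M}e(\alpha n^2+\alpha'n)|\ge\eta M$ with $0<\eta<1/2$, then $\|j\alpha\|\le\eta^{-O(1)}M^{-2}$ for some $1\le j\le\eta^{-O(1)}$. It gives $1\le j\le d^{O(1)}$ with $\|js_q/q\|\le d^{O(1)}/H$. By pigeonholing, we may assume that $j$ is the same for all these $q$. For large $C_6$, there are then integers $l_q\equiv js_q\pmod q$ with $|l_q|\le Y^k/\sqrt H$.

Let $k_1=\lfloor\log H/(3\log Y)\rfloor$. Fix the primes in all but $k_1$ blocks so that at least $Y^{k_1}d^{-O(1)}$ of our moduli remain. The product of the fixed primes exceeds $2Y^k/\sqrt H$, so the remaining $l_q$ have a common value $l$. It follows that $js_p\equiv l\pmod p$ for at least $Y^{1-O(1/C_6)}\ge Y^{0.9999}$ biased primes. Discard those dividing $j$, and cancel the common factor of $j$ and $l$.

\emph{Step 3: a common kernel.} For suitable $\varepsilon_p\in\{0,\pm1\}$, the sum $\sum_{p\in\cP}\varepsilon_p\chi_p(ja-l)$ now has mean at least $\theta Y^{0.9998}$ on $A'$. So it exceeds $2Y^{0.999}$ for at least $|A'|/Y$ elements. For these, write $ja-l=\kappa y^2$ with $\kappa$ squarefree. At most $\log N$ primes of $\cP$ divide $y$. By Lemma~\ref{lem:kernels} with $M=N^2$, at most $N^{0.02}$ values of $\kappa$ occur. One of them occurs at least $N^{0.47}$ times.
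\end{proof}

\section{Combining the estimates}\label{sec:end}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c_0$ and $\beta$ from Proposition~\ref{prop:quad}, and then $C_1$ from Corollary~\ref{cor:generic}. Replacing $X$ by $\min\{X,K\}$, we may assume that $2Y\le X\le K$.

Start from the basic family. Whenever $f_p$ has correlation greater than $\beta$ with some $\pm\chi_p(\cdot-s)$, subtract $\pm\beta\chi_p(\cdot-s)$. This lowers $\|f_p\|_2^2$ by at least $\beta^2$. We arrive at
\[
 f_p=f_p^\circ+\sum_sc_{p,s}\chi_p(\cdot-s),\qquad\sum_s|c_{p,s}|\le1/\beta,
\]
with $\ff^\circ$ as in Corollary~\ref{cor:generic}. So all but $2\sqrt N/K$ elements $a\in A$ satisfy $\sum_{p,s}c_{p,s}\chi_p(a-s)\ge Y/\log N$. Proposition~\ref{prop:quad} applies to any set of at least $\sqrt N/K$ such elements. Call a quadratic \eqref{eq:psi} \emph{rich} if $|A\cap\psi(\Z)|\ge N^{0.47}$. We conclude that all but $3\sqrt N/K$ elements of $A$ lie on rich quadratics.

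Let $\psi$ be rich. The $y\ge0$ with $\psi(y)\in[N]$ lie in an interval of length $\sqrt{jN/|\kappa|}$, and in at most $2^{\omega(j)+1}$ classes modulo $j$. Hence $|\kappa|\le N$ and
\begin{equation}\label{eq:count}
 |\psi(\Z)\cap[N]|\ll j^{-1/4}\sqrt{N/|\kappa|}.
\end{equation}
Let $\exp(L^2)\le Z\le X/2$. Suppose that $\{y\ge0:\psi(y)\in A\}$ missed $p/L$ classes modulo each of $\sqrt Z$ primes in $(Z,2Z]$. Then \eqref{eq:ls}, with $m=\lfloor\log N/(4\log2Z)\rfloor$, would bound its size by $N^{0.51-1/8+o(1)}$, contrary to richness. Thus, for all but $2\sqrt Z$ primes $p\in(Z,2Z]$, we have $p\nmid j\kappa$ and
\begin{equation}\label{eq:fill}
 A_p\text{ contains all but $p/L$ of the classes $x$ with }\chi_p(jx-l)=\chi_p(\kappa).
\end{equation}

Suppose that $t=\lfloor\log_2(1/\delta)\rfloor+1$ rich quadratics have distinct centres $l/j$. Choose $p\in\cP$ at which the centres stay distinct and \eqref{eq:fill} holds for all of them. Weil's bound shows that $2^{-t}p+O_t(\sqrt p)$ classes satisfy none of the $t$ conditions. Then $p-|A_p|\le(2^{-t}+o(1))p<\delta p$, a contradiction. So there are at most $\log_2(1/\delta)$ centres.

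Now let $\kappa\ne\kappa'$ belong to rich quadratics with the same centre. By \eqref{eq:fill}, we have $\chi_p(\kappa\kappa')=1$ for all but $4\sqrt Z$ primes in each interval $(Z,2Z]$ as above. The character $\chi=(\frac{4\kappa\kappa'}\cdot)$ is real and nonprincipal. With $\Lambda$ denoting von Mangoldt's function, we have \cite[Chapter~14]{Dav}
\[
 \sum_n\frac{\Lambda(n)(1+\chi(n))}{n^\sigma}\le\frac1{\sigma-1}+O(\log|4\kappa\kappa'|)\qquad(1<\sigma\le2).
\]
Take $\sigma=1+2/\log X$. The primes in $(X^{1/10},X]$ contribute $(e^{-1/5}-e^{-2}+o(1))\log X>\frac23\log X$ to the left side. Hence $|\kappa\kappa'|\ge X^{2c_2}$ for an absolute constant $c_2>0$.

For each centre, keep one rich quadratic whose kernel $\kappa_0$ has least absolute value. Every other kernel at this centre has $|\kappa|\ge X^{c_2}$. By Lemma~\ref{lem:kernels}, with $Z=\exp(L^2)$ and $\varepsilon_p=\chi_p(\kappa_0)$, at most $M^{1/100}$ of them have $|\kappa|\le M$. Summing \eqref{eq:count} dyadically shows that the discarded quadratics contain $O_\delta(\sqrt NX^{-c_2/3})$ elements of $[N]$. The theorem follows.
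\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Theorem~\ref{thm:main} with $\delta=1/3$ gives (i), with $\psi$ as in \eqref{eq:psi}. By \eqref{eq:count}, $j,|\kappa|\ll_\alpha1$. If $\psi(y_0)\in\Z$, then $\psi(jx+y_0)\in\Z[x]$. Choosing the most popular class $y_0\bmod j$ gives (ii).

For (iii) we use the lifting argument of \cite[Section~3.2]{CMPY}. Let $\Delta$ be the product of the primes $p\equiv1\pmod{8j|\kappa|}$ in $(\sqrt{\log N},\frac14\log N]$. Then $\Delta\le N^{1/3}$, $\omega(\Delta)\gg_\alpha\log N/L$, and $\sum_{p\mid\Delta}1/p=O(1)$. Hence $\gg_\alpha\sqrt N$ elements $a=\psi(y)$ of $A$ have $\omega((y,\Delta))=O_\alpha(1)$. For each of them, the congruence $x^2\equiv a-l\bar j\equiv\kappa\bar jy^2\pmod\Delta$ has $\gg_\alpha2^{\omega(\Delta)}$ solutions. So there are $\gg_\alpha2^{\omega(\Delta)}N/\Delta$ pairs $(a,x)$ with $a\in A$, $1\le x\le\sqrt N$ and $a-x^2\equiv l\bar j\pmod\Delta$. The integer $a-x^2$ takes $O(N/\Delta)$ values, and one value $m$ therefore occurs $\gg_\alpha2^{\omega(\Delta)}$ times.
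\end{proof}

\end{document}
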